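\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}

\title{The Brauer--Manin obstruction to strong approximation\\ on representation varieties of surface groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
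Strong approximation on homogeneous spaces is known to be governed by the \'etale Brauer--Manin obstruction. We study the same question for the equation $[a_1,b_1]\cdots[a_g,b_g]=\gamma$ in $\SL_n$, $n\geq 3$, where no transitive group action is at hand. Over any ring of $S$-integers, we prove that one Brauer class, coming from $K_2$, is the only obstruction to approximating an integral adelic solution, provided that the number of primes at which this solution degenerates is small compared with $g$. In particular, once $g$ exceeds a constant depending only on $n$, the solutions over $\Z$ are dense among those over $\Z_p$ for every $p$, and every surjection from the surface group of genus $g$ onto a group $\SL_n(\Z/q\Z)$ lifts to $\SL_n(\Z)$. The main ingredient is that every homomorphism from a surface group to $\GL_N(\Z/p^j\Z)$ is trivial on a subsurface whose complement has genus bounded in terms of $N$ alone.
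\end{abstract}

\section{Introduction}

Suppose that a system of polynomial equations over $\Z$ has been solved in $\Z_p$ for every prime $p$. One would like to find, for each modulus $q$, an integer solution that agrees with the given ones modulo $q$. This is the problem of \emph{strong approximation} for integral points. Reciprocity laws may forbid a positive answer, and the natural aim is to show that nothing else does.

For homogeneous spaces this aim has been reached. After the theorem of Kneser and Platonov on simply connected groups, and the introduction of the integral Brauer--Manin obstruction by Colliot-Th\'el\`ene and Xu \cite{CTX}, Borovoi and Demarche \cite{BD} treated connected stabilizers and Demeio \cite{De} treated arbitrary ones, under the usual non-compactness and finiteness assumptions. In all these proofs one rational point is moved around by a transitive algebraic group.

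In this article we consider the affine scheme $X=X_{g,\gamma}\subset \SL_n^{2g}$ given by
\begin{equation}\label{Eq:main}
[a_1,b_1]\cdots[a_g,b_g]=\gamma .
\end{equation}
For $\gamma=1$ it parametrizes the representations of the fundamental group of a closed surface of genus $g$. Its evident symmetries are conjugation by the centralizer of $\gamma$, which is far from transitive, and the discrete mapping class group.

The arithmetic of such equations has been studied mostly for $n=2$. There the associated character varieties are log Calabi--Yau \cite{Wh}, and for $g=1$ they are cubic surfaces of Markoff type. For the Markoff surface, solutions modulo large primes lift to integer solutions, by work of Bourgain, Gamburd and Sarnak \cite{BGS} and of Chen \cite{Ch}. Ghosh, Meiri and Sarnak \cite{GMS} studied the Hasse principle for one commutator in $\SL_2$. Coccia and Litt \cite{CL} conjecture that integral points of character varieties are potentially Zariski dense, and prove this for $\SL_2$. Here we treat all $n\geq 3$, in large genus, and for the adelic topology.

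Let $O$ be the ring of $S$-integers of a number field $K$, let $\widehat O=\prod_{v\notin S}O_v$, and let $\gamma\in\SL_n(O)$. When $O$ is the full ring of integers of a totally imaginary field, we define in Section \ref{Sec:pre} a class $\cA\in\Br X_K$, and we let $X(\widehat O)^{\cA}$ be the set of points orthogonal to it. For all other $O$ we put $X(\widehat O)^{\cA}=X(\widehat O)$. This set is closed and contains $X(O)$. For a prime number $p$, put
\[
H_p=\prod_{v\mid p,\ v\notin S}\SL_n(k_v),
\]
where $k_v$ is the residue field at $v$. We call $p$ \emph{exceptional} for a point $P\in X(\widehat O)$ if the subgroup of $H_p$ generated by the $2g$ coordinates of $P$ is neither $H_p$ nor a $p$-group.

\begin{theorem}\label{Thm:main}
For all $n\geq 3$ and $k\geq 1$ there is a constant $c=c(n,k)$ with the following property. Let $O$ be a ring of $S$-integers in a number field of degree $k$, let $\gamma\in\SL_n(O)$, and let $P\in X_{g,\gamma}(\widehat O)^{\cA}$. Let $q$ be a positive integer, and let $r$ be the number of its prime divisors that are exceptional for $P$. If $g\geq c(r+1)$, then some point of $X_{g,\gamma}(O)$ is congruent to $P$ modulo $q$.
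\end{theorem}

Thus an integral adelic point with at most $g/c-1$ exceptional primes is a limit of integral points if and only if it is orthogonal to $\cA$. The constant does not depend on $S$, on $\gamma$, on the size of the primes or on the precision required. Over $\Z$ we obtain the following.

\begin{corollary}\label{Cor:Z}
Let $n\geq 3$, $\gamma\in\SL_n(\Z)$ and $c=c(n,1)$.
\begin{enumerate}
\item[(i)] If $\Sigma$ is a finite set of primes and $g\geq c(|\Sigma|+1)$, then $X_{g,\gamma}(\Z)$ is dense in $\prod_{p\in\Sigma}X_{g,\gamma}(\Z_p)$.
\item[(ii)] If $g\geq c$, then for every $q$, every solution of \eqref{Eq:main} modulo $q$ that generates $\SL_n(\Z/q\Z)$ lifts to a solution over $\Z$.
\end{enumerate}
\end{corollary}

The idea of the proof is to use the mapping class group to make many pairs $(a_i,b_i)$ congruent to $(1,1)$ modulo $q$. We then lift the other pairs to $\SL_n(O)$, and absorb the resulting error in the trivial pairs by means of bounded generation and the congruence subgroup theorem. The class $\cA$ accounts for the congruence kernel. Most of the work lies in the first step. Its core is the next statement, in which no assumption is made on the image.

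\begin{theorem}\label{Thm:loop}
For every $N$ there is a constant $e_N$ with the following property. For every prime power $p^j$, every $g$, and all $a_1,b_1,\dots,a_g,b_g\in\GL_N(\Z/p^j\Z)$, some mapping class transforms these elements so that $(a_i,b_i)=(1,1)$ for all $i>e_N$.
\end{theorem}

With a bound depending on the order of the group, a statement of this kind is due to Dunfield and Thurston \cite[Section 6]{DT}. For free groups mapping onto simple groups of bounded rank, a uniform analogue is due to Avni and Garion \cite{AG}. Our proof takes from \cite{BGS} the idea of using twists to increase the orders of elements, and combines it with the product theorem in finite simple groups \cite{BGT,PS}. To pass from one prime to arbitrarily many we use a bordism argument that goes back to Livingston \cite{Li}.

Theorem \ref{Thm:main} falls short of full strong approximation with Brauer--Manin obstruction. It says nothing about small genus, or about points with many exceptional primes, and we do not know the answer in those cases (see Remark \ref{Rmk:limit}).

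\subsection{Structure of the paper}

Sections \ref{Sec:notation} and \ref{Sec:pre} contain the notation, the definition of $\cA$, and the results quoted from the literature. In Section \ref{Sec:main} we deduce Theorem \ref{Thm:main} and Corollary \ref{Cor:Z} from a statement on finite groups, Theorem \ref{Thm:compress}. The remaining sections prove that statement and do not use the arguments of Section \ref{Sec:main}. Section \ref{Sec:moves} treats nilpotent groups, Section \ref{Sec:one} proves Theorem \ref{Thm:loop}, and Section \ref{Sec:many} deals with many primes at once.

\section{Notation}\label{Sec:notation}

We fix $n\geq3$, a number field $K$ of degree $k$, and a finite set $S$ of places containing the archimedean ones. We write $m$ for the number of roots of unity in $K$, which is bounded in terms of $k$. The \emph{imaginary case} is the one where $K$ is totally imaginary and $S$ contains no finite place.

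We put $\Gamma=\SL_n(O)$ and let $\widehat\Gamma$ be its profinite completion. The kernel of reduction modulo $q$ is $\Gamma(q)$. The normal subgroup of $\Gamma$ generated by the elementary matrices $e_{ij}(x)$, $x\in qO$, is $E(q)$. Our conventions are $[a,b]=aba^{-1}b^{-1}$ and ${}^xa=xax^{-1}$.

A \emph{tuple} of genus $g$ in a group $Q$ is a sequence $T=((a_1,b_1),\dots,(a_g,b_g))$ of pairs of elements of $Q$. Its \emph{boundary} is $\partial T=[a_1,b_1]\cdots[a_g,b_g]$. A \emph{block} of $T$ is a run of consecutive pairs. The pair $(1,1)$ is called \emph{trivial}.

Let $\pi_g$ be the free group on $\alpha_1,\beta_1,\dots,\alpha_g,\beta_g$, so that a tuple is a homomorphism $\pi_g\to Q$. Let $M_g$ be the group of automorphisms of $\pi_g$ that fix $\prod[\alpha_i,\beta_i]$. By the Dehn--Nielsen theorem, $M_g$ is the mapping class group of a surface of genus $g$ with one boundary component. Two tuples are \emph{equivalent}, written $T\sim T'$, if they lie in one $M_g$-orbit. They then have the same boundary and generate the same subgroup. An equivalence of a block extends to the whole tuple, and an equivalence of the image of $T$ in a quotient of $Q$ lifts to $T$.

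\section{Reminders}\label{Sec:pre}

\subsection{Reminders on congruence subgroups}

\begin{theorem}[Bass--Milnor--Serre \cite{BMS}]\label{Thm:BMS}
The group $\Gamma$ is generated by elementary matrices, and $[\Gamma(q):E(q)]\leq m$ for all $q$. Outside the imaginary case, $\widehat\Gamma=\SL_n(\widehat O)$.
\end{theorem}

In the imaginary case $\widehat\Gamma$ is described as follows \cite{BMS,Moo,Ma}. For each finite place $v$, push the Steinberg extension $\St_n(K_v)$ of $\SL_n(K_v)$ along the Hilbert symbol $(\ )_v:K_2(K_v)\to\mu_m$. Together these extensions give a central extension by $\mu_m$ of the group of finite adelic points of $\SL_n$. By the reciprocity law, the image of $\St_n(K)$ in it is a copy of $\SL_n(K)$. This splitting identifies $\widehat\Gamma$ with the inverse image of $\SL_n(\widehat O)$.

\begin{theorem}[Carter--Keller--Paige; see {\cite[Corollary 3.13]{Mor}}]\label{Thm:CKP}
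There is a constant $w_0=w_0(n,k)$ such that, for every $q$, each element of $E(q)$ is a product of $w_0$ conjugates in $\Gamma$ of matrices $e_{ij}(x)$ with $x\in qO$.
\end{theorem}

\subsection{The class $\cA$}

Assume that we are in the imaginary case. Let $R$ be the coordinate ring of $X$ over $O$, and let $a_i,b_i\in\SL_n(R)$ be the universal matrices. By Whitehead's lemma, $\diag(a_i,a_i^{-1},1)$ and $\diag(b_i,1,b_i^{-1})$ lift to elements $\tilde a_i,\tilde b_i$ of the stable Steinberg group $\St(R)$. Choose a lift $\tilde\gamma\in\St_n(O)$ of $\gamma$ (with $\tilde\gamma=1$ if $\gamma=1$), and put
\[
\kappa=[\tilde a_1,\tilde b_1]\cdots[\tilde a_g,\tilde b_g]\,\tilde\gamma^{-1}\in K_2(R).
\]
The \'etale Chern class \cite{So} sends $\kappa$ to $H^2(R[1/m],\mu_m^{\otimes2})$. On fields it is the Galois symbol, up to sign. After choosing a generator of $\mu_m$ we get a class $\cA\in\Br R[1/m]$. We define $X(\widehat O)^{\cA}$ by the condition $\sum_v\inv_v\cA(P_v)=0$, that is, $\prod_v(\kappa(P_v))_v=1$.

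\begin{lemma}\label{Lem:lift}
For any $O$, a point $P\in X(\widehat O)$ lies in $X(\widehat O)^{\cA}$ if and only if it lifts to a tuple in $\widehat\Gamma$ with boundary $\gamma$.
\end{lemma}

\begin{proof}
Only the imaginary case needs an argument. The three diagonal copies of $\SL_n(K_v)$ in $\SL_{3n}(K_v)$ are perfect and commute with each other, so their inverse images in $\St(K_v)$ commute too. Hence $\kappa(P_v)$ can be computed by lifting the coordinates of $P_v$ themselves to $\St_n(K_v)$. By the description of $\widehat\Gamma$ above, every lift of $P$ to $\widehat\Gamma$ therefore has boundary $\gamma\cdot\prod_v(\kappa(P_v))_v$.
\end{proof}

\subsection{Reminders on finite groups}

\begin{theorem}[Larsen--Pink {\cite[Theorem 0.2]{LP}}]\label{Thm:LP}
Every subgroup $Q$ of $\GL_N(\F_p)$ has normal subgroups $Q_3\subset Q_2\subset Q_1$ such that $[Q:Q_1]$ is bounded in terms of $N$, $Q_1/Q_2$ is a product of simple groups of Lie type in characteristic $p$, $Q_2/Q_3$ is abelian, and $Q_3$ is a $p$-group.
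\end{theorem}

The simple groups that occur have order less than $p^{N^2}$, so their rank is bounded in terms of $N$.

\begin{theorem}\label{Thm:growth}
Let $L$ be a finite simple group of Lie type. There is $\epsilon>0$, depending only on the rank of $L$, such that:
\begin{enumerate}
\item[(i)] if $A$ generates $L$, then $A^3=L$ or $|A^3|\geq\epsilon|A|^{1+\epsilon}$;
\item[(ii)] if $V_1,V_2,V_3\subset L$ each have more than $|L|^{1-\epsilon}$ elements, then $V_1V_2V_3=L$.
\end{enumerate}
\end{theorem}

Part (i) is due to Pyber and Szab\'o \cite{PS} and to Breuillard, Green and Tao \cite{BGT}. Part (ii) is Gowers' argument, as in \cite{NP}, together with the bounds of \cite{LS} on character degrees.

\begin{theorem}[Tao {\cite[Theorem 4.6]{Ta}}]\label{Thm:Tao}
Let $U,V$ be finite non-empty subsets of a group, with $|UV|\leq\lambda\sqrt{|U||V|}$ and $\lambda\geq2$. Then there are a symmetric set $W$ containing $1$ and a set $Z$ such that $U\subset ZW$, $V\subset WZ$, and
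\[
|Z|\leq\lambda^{O(1)},\qquad |W^3|\leq\lambda^{O(1)}\sqrt{|U||V|},
\]
with absolute implied constants.
\end{theorem}

We also use Ruzsa's inequality $|U|\,|AB|\leq|AU^{-1}|\,|UB|$, valid for finite subsets of any group.

\section{Sufficiency of the Brauer--Manin obstruction}\label{Sec:main}

We begin with some comments on the hypotheses of Theorem \ref{Thm:main}.

\begin{example}
The class $\cA$ does obstruct. In the imaginary case take $\gamma=1$, a place $v\mid2$, and units $u,u'\in O_v^*$ whose quadratic Hilbert symbol is $-1$. Let $P_v$ have first pair
\[
\big(\diag(u,u^{-1},1,\dots,1),\ \diag(u',1,u'^{-1},1,\dots,1)\big),
\]
and let all other pairs, at all places, be trivial. Then $\kappa(P_v)=\{u,u'\}$, so $P\notin X(\widehat O)^{\cA}$. No odd prime is exceptional for $P$.
\end{example}

\begin{remark}\label{Rmk:limit}
A condition of the form $g\gg r$ is the limit of our method. Take $2g$ odd primes and a basis of the characters $\pi_g\to\{\pm1\}$, and use one character at each prime to define a diagonal representation. The resulting tuple is injective on $H_1(\pi_g,\Z/2\Z)$, so no equivalent tuple has a trivial pair.
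\end{remark}

The definition of an exceptional prime makes sense for any tuple in $\SL_n(O/qO)$ and any $p\mid q$. The following is proved in Section \ref{Sec:many}.

\begin{theorem}\label{Thm:compress}
There is a constant $c_0=c_0(n,k)$ such that every tuple in $\SL_n(O/qO)$ with $r$ exceptional primes is equivalent to one in which all pairs after the first $c_0(r+1)$ are trivial.
\end{theorem}

\subsection{Preliminaries for the proof of Theorem \ref{Thm:main}}

\begin{lemma}\label{Lem:width}
For every $q$ we have $E(q^2)\subset[\Gamma(q),\Gamma(q)]$. There is a constant $w=w(n,k)$ such that each element of $[\Gamma(q),\Gamma(q)]$ is a product of $w$ commutators of elements of $\Gamma(q)$.
\end{lemma}

\begin{proof}
For distinct $i,j,l$ we have $e_{ij}(q^2x)=[e_{il}(q),e_{lj}(qx)]$. By Theorem \ref{Thm:CKP}, each element of $E(q^2)$ is therefore a product of $w_0$ commutators in $\Gamma(q)$. Since $[\Gamma(q),\Gamma(q)]\subset\Gamma(q^2)$, the group $[\Gamma(q),\Gamma(q)]/E(q^2)$ has order at most $m$. It is generated by the classes of commutators, so $w_0+m$ commutators suffice.
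\end{proof}

\subsection{Proof of Theorem \ref{Thm:main}}

\begin{proof}[Proof of Theorem \ref{Thm:main}]
Put $c=c_0+w$. By Lemma \ref{Lem:lift}, $P$ lifts to a tuple $\widehat P$ in $\widehat\Gamma$ with boundary $\gamma$. The group $M_g$ acts compatibly on tuples in $\Gamma$, in $\widehat\Gamma$ and in $\SL_n(O/qO)$, and it preserves boundaries. By Theorem \ref{Thm:compress} we may thus assume that the last $w$ pairs of $P$ are trivial modulo $q$.

Choose $a_i,b_i\in\Gamma$ with the same images as the coordinates of $\widehat P$ in the finite group $\Gamma/E(q^2)$. They are congruent to the coordinates of $P$ modulo $q$, and they lie in $\Gamma(q)$ for $i>g-w$. Hence
\[
\eta=\Big(\prod_{i\leq g-w}[a_i,b_i]\Big)^{-1}\gamma\ \in\ \Big(\prod_{i>g-w}[a_i,b_i]\Big)E(q^2)\ \subset\ [\Gamma(q),\Gamma(q)].
\]
By Lemma \ref{Lem:width}, $\eta$ is the boundary of a tuple of genus $w$ in $\Gamma(q)$. Substituting this tuple for the last $w$ pairs gives the required point of $X(O)$.
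\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Z}]
Lemma \ref{Lem:width} with $q=1$ shows that $X(\Z)\neq\emptyset$. So local points given at finitely many primes extend to a point of $X(\widehat\Z)$. Part (i) follows by applying Theorem \ref{Thm:main} to moduli supported on $\Sigma$.

For (ii), no divisor $p$ of $q$ is exceptional, so it remains to lift the solution to $\Z_p$. By Hensel's lemma it suffices to show that $\partial:\SL_n^{2g}\to\SL_n$ has surjective differential at any tuple generating $\SL_n(\F_p)$. Let $\lambda$ be a linear form on $\mathfrak{sl}_n(\F_p)$ that kills the image. Write $\lambda x$ for $\lambda\circ\mathrm{Ad}(x)$, and $(a,b)$ for the first pair. Varying $a$ gives $\lambda=\lambda aba^{-1}$, and varying $b$ gives $\lambda a=\lambda[a,b]=\lambda b^{-1}$. So $\lambda$ is fixed by $aba^{-1}$ and $ab$, hence by $a$ and $b$. Continuing with the later pairs, we see that $\lambda$ is fixed by $\SL_n(\F_p)$. Conjugating the off-diagonal matrix units by elementary matrices then shows that $\lambda=0$, as $n\geq3$.
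\end{proof}

\section{Moves on tuples}\label{Sec:moves}

The following substitutions preserve the boundary and are invertible, so they are equivalences. Here $B$ and $C$ denote blocks.
\begin{align*}
\text{(M1)}\quad&(a,b)\mapsto(ab,b),\qquad(a,b)\mapsto(a,ba),\qquad(a,b)\mapsto(aba^{-1},a^{-1});\\
\text{(M2)}\quad&(B,C)\mapsto({}^{\partial B}C,B);\\
\text{(M3)}\quad&((x,y),(a,b))\mapsto((xt^{-1},{}^ty),(ta,b)),\qquad t=y^{-1}aba^{-1};\\
\text{(M4)}\quad&((x,y),C)\mapsto((xt^{-1},{}^ty),{}^tC),\qquad t=y^{-1}\partial C.
\end{align*}
Moves (M3) and (M4) leave $t$ unchanged, so their $j$-th powers are obtained by replacing $t$ with $t^j$, for any $j\in\Z$. By (M2) and its inverse, a block can be carried to any position; it gets conjugated, and the other pairs do not change. A block with boundary $1$ can be carried anywhere with no change at all.

\subsection{Values of simple loops}

Let $\Lambda_g\subset\pi_g$ be the $M_g$-orbit of $\alpha_1$. For a tuple $T$, let $V(T)$ be the image of $\Lambda_g$. This is the set of first entries of the tuples equivalent to $T$.

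\begin{lemma}\label{Lem:values}
Let $T$ be a tuple of genus $g$.
\begin{enumerate}
\item[(i)] $V(T)$ contains every $a_i$, every $b_i^{-1}$, and $V(B)$ for every block $B$.
\item[(ii)] If $B$ and $C$ are disjoint blocks and $B$ precedes $C$, then $V(B)V(C)\subset V(T)$.
\item[(iii)] Given $h<g$ and $t\in V(T)$, there is a tuple equivalent to $T$ that begins with $((x,y),C)$, where $C$ has genus $h$ and $y^{-1}\partial C=t$.
\item[(iv)] If $|V(T)|<g$, then $1\in V(T)$. If $1\in V(T)$, then $T$ is equivalent to a tuple containing a pair $(a,1)$.
\item[(v)] If $V(T)$ contains an element of order $s$, then $|V(T)|\geq s$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By (M2), any pair can be put last with its entries unchanged. So all the $\alpha_i$ lie in one orbit. The inverse of the third move (M1) makes $b_i^{-1}$ the first entry of its pair.

(ii) Enlarging $C$, we may assume that the blocks are adjacent. We work with the universal tuple in $\pi_g$. The mapping class groups of $B$ and $C$ act transitively on $V(B)\times V(C)$, so it suffices to check one product. Let $(x,y)$ be the last pair of $B$ and $(a,b)$ the first pair of $C$. Then $y^{-1}\in V(B)$ and $ab\in V(C)$, and their product is the entry $ta$ in (M3).

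(iii) Apply $(x,y)\mapsto(x,yx)$ and then the inverse of (M4). The first entry becomes $x\cdot(yx)^{-1}\partial C=y^{-1}\partial C$. So this word lies in the orbit $\Lambda_g$, and it can be given any value in $V(T)$.

(iv) By (ii), all products $a_ia_{i+1}\cdots a_j$ lie in $V(T)$. If $|V(T)|<g$, two of the products $a_1\cdots a_j$ coincide, and so some $a_i\cdots a_j$ equals $1$. For the second claim, note that $(1,b)\sim(b,1)$.

(v) If a pair $(a,b)$ has $a$ of order $s$, then the $s$ elements $(ba^j)^{-1}$ lie in $V(T)$, by (M1) and (i).
\end{proof}

\subsection{Sliding a handle}

Write the generators of $\pi_{h+1}$ as those of $\pi_h$ followed by $\alpha,\beta$, and put $\zeta=\alpha\beta\alpha^{-1}$. Let $F=\pi_h*\langle\zeta\rangle\subset\pi_{h+1}$, and let $u\mapsto\bar u$ be the projection $F\to\pi_h$ that kills $\zeta$. Let $\cP$ be the group of those $\sigma\in M_{h+1}$ such that
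\[
\sigma(F)=F,\qquad\overline{\sigma(x)}=x\ \ (x\in\pi_h),\qquad\sigma(\beta)=\beta,\qquad\sigma(\alpha)=u_\sigma\alpha\ \text{ with }u_\sigma\in F .
\]
We have $u_{\sigma\sigma'}=\sigma(u_{\sigma'})u_\sigma$, so $\sigma\mapsto\bar u_\sigma$ is an anti-homomorphism $\cP\to\pi_h$.

\begin{lemma}\label{Lem:slide}
The map $\sigma\mapsto\bar u_\sigma$ is surjective. Consequently, in any tuple, a pair $(a,1)$ can be replaced by $(ua,1)$, for any $u$ in the subgroup generated by the other pairs, without changing those pairs.
\end{lemma}

\begin{proof}
Apply (M3) to the last two pairs, and then $(x,y)\mapsto(xy^{-1},y)$ to the first of them. This is an element of $\cP$ with $\bar u_\sigma=\beta_h^{-1}$. The image of $\cP$ is a subgroup stable under $M_h$, so it contains $\Lambda_h$, which generates $\pi_h$. For the second claim, carry the pair to the last position. The tuple then kills $\zeta$, so $\cP$ acts as stated.
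\end{proof}

For a finite group $Q$, let $e(Q)$ be the least integer such that every tuple in $Q$ is equivalent to one with at most $e(Q)$ non-trivial pairs. These pairs can be put first. The number $e(Q)$ does not increase on passing to a subgroup or a quotient.

\begin{lemma}\label{Lem:basic}
\begin{enumerate}
\item[(i)] $e(Q)\leq2|Q|$.
\item[(ii)] If $Q'$ is normal in $Q$, then $e(Q)\leq e(Q')+e(Q/Q')$.
\item[(iii)] If $Q$ is abelian and generated by $d$ elements, then $e(Q)\leq d$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) This is the pigeonhole argument of \cite{DT}. By repeated use of Lemma \ref{Lem:values}(iv), all but $|Q|$ pairs can be given the form $(a,1)$. At most $|Q|$ of these generate the same subgroup as all of them, and Lemma \ref{Lem:slide} makes the others trivial.

(ii) Make all but the first $e(Q/Q')$ pairs lie in $Q'$, and then work on the block that they form.

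(iii) Lift the tuple to $\Z^d$, so that it is given by $d$ linear forms on $\Z^{2g}$. The group $M_g$ surjects onto $\mathrm{Sp}_{2g}(\Z)$, which is transitive on primitive vectors. So the first form can be made to vanish after the first pair. Acting on the remaining pairs, we make the second form vanish after the second pair, and so on.
\end{proof}

\subsection{Nilpotent groups}

\begin{proposition}\label{Prop:nilp}
Let $Q$ be a finite nilpotent group in which every subgroup is generated by $d$ elements. Then $e(Q)\leq2d$.
\end{proposition}

\begin{proof}
We may assume that the given tuple generates $Q$. Let $l$ be the product of the primes dividing $|Q|$, and put $\Phi(G)=[G,G]G^l$ for any group $G$. Then $Q_0=\Phi(\Phi(Q))$ lies in the Frattini subgroup of $Q$. By Lemma \ref{Lem:basic} we may assume that the tuple consists of a block $B$ of genus $h=2d$, followed by pairs in $Q_0$. Then $B$ generates $Q$, and so does every block congruent to $B$ modulo $Q_0$.

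Put $Q_{j+1}=[Q_j,Q]Q_j^l$. This series reaches $1$. We claim that if $a,b\in Q_j$, then
\[
(B,(a,b))\sim(B',(a',b))\quad\text{with }a'\in Q_{j+1}\text{ and }B'\equiv B\bmod Q_j .
\]
Granting this, we apply the third move (M1) and the claim again, and both entries land in $Q_{j+1}$. By induction the pair becomes trivial. We then carry it to the end and treat the next pair.

To prove the claim, let $\rho:\pi_{h+1}\to Q$ be the tuple $(B,(a,b))$. Every $\sigma\in\cP$ fixes $b$, and fixes $B$ modulo $Q_j$. Let $\chi:F\to\Z/l\Z$ be the exponent sum of $\zeta$. Modulo $Q_{j+1}$ the element $b$ is central, has order dividing $l$, and equals $\rho(\zeta)$. Therefore
\[
\rho(\sigma(\alpha))\equiv\rho(\bar u_\sigma)\,b^{\chi(u_\sigma)}\,a\mod Q_{j+1}.
\]
The map $\sigma\mapsto\chi\circ\sigma-\chi$ is a homomorphism from $\cP$ to $\mathrm{Hom}(\pi_h,\Z/l\Z)$, so it vanishes on $\Phi(\cP)$. By the formula for $u_{\sigma\sigma'}$, the map $\sigma\mapsto\chi(u_\sigma)$ is then a homomorphism on $\Phi(\cP)$, so it vanishes on $\Phi(\Phi(\cP))$. Finally, $\sigma\mapsto\rho(\bar u_\sigma)$ maps $\cP$ onto $Q$ by Lemma \ref{Lem:slide}. It thus maps $\Phi(\Phi(\cP))$ onto $Q_0$. Any $\sigma\in\Phi(\Phi(\cP))$ with $\rho(\bar u_\sigma)=a^{-1}$ proves the claim.
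\end{proof}

\begin{remark}\label{Rmk:rank}
Every $p$-subgroup of $\GL_N(\Z/p^j\Z)$ is generated by $3N^2$ elements. Indeed, the kernel of reduction modulo $p$ (modulo $4$ if $p=2$) in $\GL_N(\Z_p)$ is uniform of dimension $N^2$, so its closed subgroups are generated by $N^2$ elements \cite[Chapters 3--5]{DDMS}. The quotient by this kernel has order at most $p^{2N^2}$.
\end{remark}

\section{Approximation at one prime}\label{Sec:one}

This section is devoted to Theorem \ref{Thm:loop}. The main case is that of a simple group.

\begin{proposition}\label{Prop:simple}
Let $L$ be a finite simple group of Lie type, let $h\geq1$, and let $T$ be a tuple of genus $g$ in $L$. Assume that every block of genus $h$ of every tuple equivalent to $T$ generates $L$. If $g$ is large enough in terms of $h$ and the rank of $L$, then $1\in V(T)$.
\end{proposition}

\begin{proof}
Fix a faithful irreducible representation $L\subset\GL_\nu(\overline\F_p)$ with $\nu$ bounded in terms of the rank; a non-trivial composition factor of the adjoint representation will do. Suppose that $1\notin V(T)$, and let $s$ be the largest order of an element of $V(T)$. In this proof a block is a block of any tuple equivalent to $T$. For $u\geq1$ there are at most $u^2$ roots of unity of order at most $u$. So the elements of $L$ of order at most $u$ have at most $u^{2\nu}$ distinct traces.

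\smallskip
\emph{Step 1. If a block $B$ has genus $h_1=\nu^2h$, then $V(B)\cup\{1\}$ spans the algebra of $\nu\times\nu$ matrices.}

Cut $B$ into blocks $B_1,B_2,\dots$ of genus $h$. The spans of the sets $(V(B_1)\cup\{1\})\cdots(V(B_i)\cup\{1\})$ increase with $i$. If two consecutive spans agree, their common value is stable under right multiplication by a generating set of $L$. It is then the whole algebra, by Burnside's theorem. So the whole algebra is reached within $\nu^2$ steps, and Lemma \ref{Lem:values}(ii) concludes.

\smallskip
\emph{Step 2. If a block $B$ is followed by at least $h_1$ pairs, then $|V(B)|\leq s^{2\nu^3}$.}

Let $C$ be the block of genus $h_1$ after $B$, and choose a basis of the matrix algebra in $V(C)\cup\{1\}$. An element $x\in V(B)$ is determined by the traces $\tr(xz)$, with $z$ in this basis. Each $xz$ lies in $V(T)$, so there are at most $(s^{2\nu})^{\nu^2}$ possibilities.

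Applying this and Lemma \ref{Lem:values}(iv) to the first $g-h_1$ pairs gives $g-h_1\leq s^{2\nu^3}$. We may therefore assume that $s$ is as large as we wish.

\smallskip
\emph{Step 3. Let $f\geq 1$. If $g$ is large enough in terms of $f$, $h$ and $\nu$, then some tuple equivalent to $T$ begins with $f$ blocks $E_i$ of genus $2h_1$ satisfying $|V(E_i)|\geq u$, where $u=s^{1/(4\nu^5)}$.}

By Lemma \ref{Lem:values}(iii) we may assume that $T$ begins with
\[
\big((x,y),\ C_f,\dots,C_1,\ D_1,\dots,D_f\big),
\]
where the $C_i$ and $D_i$ have genus $h_1$, and $t=y^{-1}\partial(C_f,\dots,C_1)$ has order $s$. The $j$-th power of (M4) conjugates all the $C_i$ by $t^j$ and does not change the $D_i$. Now carry the block $({}^{t^j}C_1,D_1)$ to the front, then the block $({}^{t^j}C_2,D_2)$, and so on. We obtain blocks $E_i$ conjugate to $({}^{t^j}C_i,D_i)$.

For each $i$, choose bases of the matrix algebra in $V(C_i)\cup\{1\}$ and in $V(D_i)\cup\{1\}$. Let $z$ and $z'$ run through them. The $\nu^4$ traces $\tr(t^jzt^{-j}z')$ determine conjugation by $t^j$. They thus determine $j$ modulo $s$, since $L$ has trivial centre. Hence there are at most $u^{2\nu^5}=\sqrt s$ values of $j$ modulo $s$ for which all the elements $t^jzt^{-j}z'$ have order at most $u$. Once $s>f^2$, some $j$ avoids these values for all $i$. For this $j$, each $V(E_i)$ contains an element of order greater than $u$, and Lemma \ref{Lem:values}(v) applies.

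\smallskip
\emph{Step 4. Conclusion.}

Let $\delta>0$ be small, depending only on the rank. Choose $J$ with $(1+\delta)^J>8\nu^8$, and apply Step 3 with $f=3^J$, leaving at least $h_1$ pairs at the end. For $0\leq j\leq J$, let $\mu_j$ be the minimum of $\log|V(I)|$ over all unions $I$ of $3^j$ consecutive blocks $E_i$. By Steps 2 and 3, $\mu_J\leq8\nu^8\mu_0$. So $\mu_{j+1}\leq(1+\delta)\mu_j$ for some $j<J$.

Put $M=\exp(\mu_j)$. Since $M\geq u$, we may assume that $M^\delta\geq(4h+1)^3$. Take a union $I$ that attains $\mu_{j+1}$, cut it into three equal parts, and let $V_1,V_2,V_3$ be their sets of values. Then
\[
M\leq|V_i|\leq M^{1+\delta},\qquad|V_1zV_3|\leq M^{1+\delta}\quad\text{for }z\in V_2\cup\{1\}.
\]
Theorem \ref{Thm:Tao}, applied to $V_1$ and $V_3$, gives a symmetric set $W$ containing $1$ such that
\[
|W|\geq M^{1-O(\delta)},\qquad|W^3|,\ |V_1W|,\ |WV_3|\leq M^{1+O(\delta)}.
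\]
For $z\in V_2$, two applications of Ruzsa's inequality give
\[
|WzW|\leq\frac{|WV_1^{-1}|\;|V_1zV_3|\;|V_3^{-1}W|}{|V_1|\,|V_3|}\leq M^{1+O(\delta)} .
\]
By Lemma \ref{Lem:values}(i), $V_2$ contains a generating set $Y$ of $L$ with $|Y|\leq2h$. Put $A=W\cup Y\cup Y^{-1}$. The set $A^3$ is covered by at most $(4h+1)^3$ sets, each of which is a two-sided translate of $W^3$ or has the form $Wz^{\pm1}W$ with $z\in Y$. Thus
\[
|A|\geq M^{1-O(\delta)},\qquad|A^3|\leq M^{1+O(\delta)} .
\]
For $\delta$ small and $M$ large, Theorem \ref{Thm:growth}(i) forces $A^3=L$. So $M\geq|L|^{1-O(\delta)}$. Theorem \ref{Thm:growth}(ii) now gives $1\in V_1V_2V_3\subset V(T)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:loop}]
By Lemma \ref{Lem:basic}(ii), Proposition \ref{Prop:nilp} and Remark \ref{Rmk:rank}, it suffices to bound $e(\GL_N(\F_p))$. For a subgroup $Q\subset\GL_N(\F_p)$, let $Q^+$ be the subgroup generated by its elements of $p$-power order.

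We first bound $e(Q/Q^+)$. By the Frattini argument and the Schur--Zassenhaus theorem, $Q/Q^+$ is a quotient of a subgroup of $Q$ of order prime to $p$. By Theorem \ref{Thm:LP}, that subgroup has an abelian normal subgroup of bounded index. The latter is diagonalizable over $\overline\F_p$, hence generated by $N$ elements. Lemma \ref{Lem:basic} thus bounds $e(Q/Q^+)$ in terms of $N$.

We now show by induction on $i$ that $e(Q)$ is bounded in terms of $N$ and $i$ whenever $|Q^+|<p^i$. The case $i=1$ has just been settled, and the case $i=N^2$ is what we need.

For the step from $i$ to $i+1$, we may assume that $Q=Q^+\neq1$. Such a group acts trivially on any set with fewer than $p$ elements. So its proper subgroups have index at least $p$, and hence order less than $p^i$. By induction there is a bounded $h$ such that $e(Q')<h$ for every proper subgroup $Q'$.

It suffices to produce one trivial pair whenever the genus exceeds a bound depending on $N$ and $h$, since we can then iterate. For this it suffices to find, in an equivalent tuple, a block of genus $h$ that generates a proper subgroup. Suppose that there is none, and let $L$ be a simple quotient of $Q$. We reach a contradiction by making $h$ pairs trivial in $L$.

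If $L$ is cyclic or of bounded order, Lemma \ref{Lem:basic} does this. Otherwise $L$ is of Lie type and of bounded rank, by Theorem \ref{Thm:LP}. Applying Proposition \ref{Prop:simple} and Lemma \ref{Lem:values}(iv) to $h$ disjoint large blocks, we obtain $h$ pairs of the form $(a,1)$ in $L$. The remaining pairs generate $L$, so Lemma \ref{Lem:slide} makes these $h$ pairs trivial in $L$.
\end{proof}

\section{Adding places}\label{Sec:many}

The group $H_p$ embeds in $\GL_{nk}(\F_p)$. By Theorem \ref{Thm:loop}, each prime therefore costs at most $e_{nk}$ pairs. In this section we show that the primes at which the tuple generates $H_p$ cost a bounded number of pairs altogether. The constants depend on $K$ and $S$ only through $k$.

\subsection{A lemma on bordisms}

\begin{lemma}\label{Lem:bordism}
For every $h$ there are constants $f$ and $p_0$, depending on $h,n,k$, with the following property. Let $p>p_0$, and let $D$ be a tuple of genus $h$ in $H_p$ with $\partial D=1$. Then one can append to $D$ at most $f$ pairs of the form $(a,1)$, $a\in H_p$, so that the result is equivalent to a tuple all of whose pairs have this form.
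\end{lemma}

\begin{proof}
We first recall the argument of \cite{Li}. In any group $G$, a tuple with boundary $1$ defines a map from a closed oriented surface to $BG$, hence a class in $H_2(G,\Z)$. Since $H_2$ agrees with oriented bordism in this degree, if the class vanishes then the map extends over a compact connected oriented $3$-manifold bounded by the surface. Such a manifold is obtained from a collar of its boundary by attaching $1$-handles and then one handlebody. Each $1$-handle appends a pair $(a,1)$. On the boundary of the handlebody we can choose generators for which all the $\beta_i$ are meridians. So the conclusion of the lemma holds for tuples with class zero, with no bound on the number of pairs.

Suppose now that the lemma fails. Take counterexamples with $f$ and $p$ tending to infinity, and form their ultraproduct. We get a tuple $D^*$ with boundary $1$ in a group $G=\prod_i\SL_n(F_i)$. There are at most $k$ factors, and each $F_i$ is an ultraproduct of finite fields and has characteristic $0$. The factors are perfect, so by the theorems of Steinberg and Matsumoto \cite{St,Ma},
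\[
H_2(G,\Z)=\bigoplus_iK_2(F_i).
\]
Put $\theta(u)=\diag(u,u^{-1},1,\dots,1)$. In the $i$-th factor, the commuting pair $(\theta(u),\theta(u'))$ has class $\pm2\{u,u'\}$ (see \cite[\S8]{Mi}).

Moreover $K_2(F_i)=2K_2(F_i)$. Indeed, if $u$ is not a square, then any $u'$ is the norm of some $y\in F_i(\sqrt u)$, as it would be in a finite field. So $\{u,u'\}$ is twice the transfer of $\{\sqrt u,y\}$.

We can therefore cancel the class of $D^*$ by appending finitely many pairs $(\theta(u),\theta(u'))$, each lying in one factor. After appending finitely many further pairs $(a,1)$, a certain mapping class brings every pair to the form $(a,1)$. By \L o\'s's theorem the same holds for almost all of our counterexamples, with a fixed number of appended pairs. But over a finite field a pair $(\theta(u),\theta(u'))$ generates a cyclic group. It is thus equivalent to a pair $(a,1)$, by (M1) and Euclid's algorithm. This is a contradiction.
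\end{proof}

\subsection{Proof of Theorem \ref{Thm:compress}}

Put $d=kn^2$. Each $H_p$ is generated by $d$ elementary matrices. For $p>3$, every element of $H_p$ is a commutator \cite{Th}. Let $f$ and $p_0\geq3$ be given by Lemma \ref{Lem:bordism} for $h=e_{nk}+6(d+1)$.

Groups $H_p$ with distinct $p>3$ have no common simple quotient. By Goursat's lemma, a subgroup of a finite product of them is the whole product as soon as it surjects onto each factor.

\begin{proposition}\label{Prop:many}
Let $\Pi$ be a finite set of primes greater than $p_0$, and let $g\geq d+1+h+f$. Every tuple of genus $g$ that generates $Q=\prod_{p\in\Pi}H_p$ is equivalent to one in which all pairs after the first $d+1$ are trivial.
\end{proposition}

\begin{proof}
We argue by induction on $|\Pi|$, the empty case being clear. Write $Q=Q'\times H$ with $H=H_p$. By the inductive hypothesis and Theorem \ref{Thm:loop}, we may assume that the tuple consists of a block $B$ of genus $d+1$, then a block $D$ of genus $e_{nk}$ in $H$, then trivial pairs.

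\smallskip
\emph{Step 1. For any pair $(x,y)$ of $B$ and any $z\in H$, we can replace $(x,y)$ by $(xz,z^{-1}yz)$ and keep the other pairs of $B$. The cost is that two trivial pairs become pairs in $H$, which we add to $D$.}

The whole tuple generates $Q$. So, by Lemma \ref{Lem:slide} and (M1), two trivial pairs can be turned into $((1,b'),(1,b))$ for any $b,b'\in H$. After (M3), the second of them is $C=(b'^{-1}b,b)$, which is an arbitrary pair in $H$, and the first has boundary $(\partial C)^{-1}$.

Carry $C$ to the position just after $(x,y)$. This conjugates $\partial C$ by an element that does not depend on $C$. Hence its boundary $\omega$ on arrival can be any element of $H$. Apply (M4), and then the inverse of the first move (M1) to the pair on the left. With $t=y^{-1}\omega$, that pair becomes
\[
(xy^{-1}t^{-1},\ tyt^{-1})=(xz,\ z^{-1}yz),\qquad z=y^{-1}\omega^{-1}y .
\]
Here $z$ can be any element of $H$. Finally carry $C$ back. It stays in the normal subgroup $H$ throughout.

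\smallskip
\emph{Step 2. With three applications of Step 1, the $H$-component of a pair of $B$ can be given any value, while its $Q'$-component is unchanged.}

We describe the $H$-components. The first application makes the pair of the form $(1,y)$. By the third move (M1) it becomes $(y,1)$. The second application turns this into $(y',1)$ with $y'$ arbitrary, and undoing the move gives $(1,y')$. The third application gives $(z,z^{-1}y'z)$, which is an arbitrary pair.

\smallskip
\emph{Step 3. Conclusion.}

Give the first $d$ pairs of $B$ the $H$-components $(x_i,1)$, where the $x_i$ generate $H$. Give the last pair an $H$-component whose commutator is the $H$-component of the boundary of the whole tuple. Now $B$ surjects onto $Q'$ and onto $H$, so it generates $Q$. The enlarged block $D$ lies in $H$, has genus $h$, and satisfies $\partial D=1$. At least $f$ trivial pairs remain.

Use Lemma \ref{Lem:slide} to turn trivial pairs into the pairs $(a,1)$ required by Lemma \ref{Lem:bordism}. That lemma brings all the pairs after $B$ to the form $(a,1)$. Since $B$ generates $Q$, Lemma \ref{Lem:slide} makes all of them trivial.
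\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:compress}]
By taking $c_0\geq d+1+h+f$, we may assume that $g\geq d+1+h+f$. Let $\Pi$ be the set of primes $p\mid q$ such that $p>p_0$ and the tuple generates $H_p$. By Proposition \ref{Prop:many}, we may assume that the pairs after the first $d+1$ are trivial in $\prod_{p\in\Pi}H_p$.

At most $r+p_0$ divisors $p$ of $q$ are exceptional or satisfy $p\leq p_0$. For each of them in turn, we apply Theorem \ref{Thm:loop} to the image in $H_p$ of the remaining block, and set aside $e_{nk}$ more pairs.

The block that is left generates a $p$-group in $H_p$ for every $p\mid q$. The kernel of $\SL_n(O/p^jO)\to H_p$ is a $p$-group, and $\SL_n(O/p^jO)$ embeds in $\GL_{nk}(\Z/p^j\Z)$. So this block generates a nilpotent subgroup of $\SL_n(O/qO)$. By Remark \ref{Rmk:rank}, all subgroups of it are generated by $3(nk)^2$ elements, and Proposition \ref{Prop:nilp} applies. In total, at most
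\[
d+1+(r+p_0)e_{nk}+6(nk)^2
\]
pairs remain non-trivial, which proves the theorem.
\end{proof}

\end{document}
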